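\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,xspace}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\nrm}{|\!|\!|}
\newcommand{\Afem}{$\mathbf{hp}$-\textbf{AFEM}\xspace}
\newcommand{\Nearbest}{$\mathbf{hp}$-\textbf{NEARBEST}\xspace}
\newcommand{\Reduce}{\textbf{REDUCE}\xspace}
\newcommand{\Mincut}{\textbf{MINCUT}\xspace}
\newenvironment{algo}{\begin{tabbing}\hspace*{6mm}\=\hspace{4ex}\=\hspace{4ex}\=\hspace{4ex}\=\kill}{\end{tabbing}}

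\title{\bf Instance Optimality of Conforming $\mathbf{hp}$-AFEM\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an adaptive $hp$-finite element method for second order elliptic problems in any dimension $n\ge2$ whose conforming Galerkin solutions are instance optimal, uniformly in the polynomial degrees. Every space in which it solves a problem has optimal size up to a fixed factor, and the work per iteration is polynomial in that size. Near-best conforming $hp$-partitions are computed as minimum cuts. Error reduction follows from a moment preserving interpolation operator, which gives $p$-robust saturation on simplicial meshes of any dimension.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

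A suitable combination of mesh grading and variable polynomial degree resolves the corner singularities of elliptic problems at an exponential rate; see \cite{Sch}. An adaptive method should find such a combination unaided. Ideally it is \emph{instance optimal}: for each solution and each tolerance, it uses at most a fixed multiple of the degrees of freedom that the best choice would use. For the $h$-version, optimal rates go back to \cite{BDD} and instance optimality to \cite{DKS}.

For the $hp$-version, the basic result is due to Canuto, Nochetto, Stevenson and Verani \cite{CNSV}. Their method alternates a coarsening step, which is Binev's $hp$-tree algorithm \cite{Bi}, with an error reduction step. They show for $n=1,2$ that the coarsened partitions are instance optimal for a broken error functional. For $n=1$ this controls all spaces used by the method. For $n=2$, where they treat the Poisson equation, it does not: the coarsened partitions have hanging nodes, and the conforming spaces that carry the Galerkin solutions are not shown to have optimal size \cite[Remark 2.3 and Sect.~5]{CNSV}.

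Later work has improved the reduction step. In \cite{CNSV17}, a $p$-robust error reduction was derived from saturation estimates on a reference triangle, which were tested numerically. Saturation was proved on the square in \cite{CNSV19}, and recently on triangular meshes by Ding and Li \cite{DL}. For $h$-refinement at a fixed degree, \cite{CDGV} obtains $p$-robust contraction under a criterion that can be checked a posteriori. These results do not control the size of the conforming $hp$-partitions, and we know of no $p$-robust saturation result on tetrahedra. In this paper we obtain optimal control of all Galerkin spaces in every dimension.

\subsection{Challenges of conforming $hp$-approximation}

\noindent{\bf Completion is too expensive.}
When hanging nodes are removed, a large element of high degree may be cut into many pieces, all of which inherit that degree. This can square the number of degrees of freedom, and for some solutions no conforming partition does better (Proposition~\ref{P:gap}). A conforming method must therefore be compared with conforming partitions, and conformity must be part of the optimization. Binev, Fierro and Veeser \cite{BFV} achieve this for $h$-approximation. With variable degrees, the choice between bisection and enrichment on one element affects its neighbors, so the subtrees can no longer be treated separately.

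\medskip\noindent{\bf Constants depend on the degree.}
The comparison of broken and conforming errors in \cite[Theorem 5.1]{CNSV} loses a factor $(1+\log p)^{3/2}$, and the reduction step there needs more than $p^2$ iterations. The known remedies, namely \cite{EV,Vo} for the first loss and \cite{DL} for the second, rely on polynomial trace liftings that are specific to triangles or tetrahedra.

\subsection{Our contributions}

We keep the outer loop of \cite{CNSV} and replace both of its modules. Our main result, Theorem~\ref{T:main}, gives conforming Galerkin solutions $\bar u_i$ on partitions $\bar\cD_i$ such that
\[
|u-\bar u_i|_{H^1(\Omega)}\le\eps_i:=2^{-i}\eps_0,\qquad \#\bar\cD_i\le C\,\#\cD
\]
for \emph{every} conforming $hp$-partition $\cD$ whose error, including weighted data oscillation, is at most $\eps_{i-1}$. The degrees in $\cD$ are arbitrary, and $C$ does not depend on them. The diffusion matrix need only be piecewise continuous. No other Galerkin problems are solved.

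\medskip\noindent{\bf Conforming partitions are cuts.}
We regard each simplex as an arc in an infinite network, whose cuts are the conforming meshes. A minimum cut can be found by exploring a part of the network of size proportional to its value. This yields near-best conforming $hp$-partitions of size $N$ with $\cO(N^2\log N)$ operations (Theorem~\ref{T:nearbest}). Penalizing the size of a tree by a multiplier is classical \cite{CLG}, and so is the solution of closure problems by minimum cuts \cite{Pi}.

\medskip\noindent{\bf One operator removes both losses in $p$.}
Theorem~\ref{T:fortin} provides an interpolation operator that preserves moments, is controlled by the local best errors, and raises the degrees only proportionally. It implies $p$-robust saturation for all $n$ and for variable degrees. Averaged Legendre projections with endpoint corrections were used on edges in \cite{DL}. We average on the whole simplex, by means of a square function estimate (Lemma~\ref{L:square}), and need no $H^{1/2}$-stable liftings.

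\medskip\noindent{\bf The energy error alone.}
One more coarsening step removes the oscillation from the benchmark (Theorem~\ref{T:energy}). For $n=2$, the factor in the cardinality can then be taken arbitrarily close to $1$. For $n\ge3$ we obtain such a factor only at the price of an algebraic factor in the error. This still retains exponential rates with almost the optimal exponent.

\medskip
We assume exact integration and exact solution of linear systems, and we do not claim linear complexity. Sect.~\ref{S:frame} presents the method and the main theorem. Sects.~\ref{S:nearbest} and~\ref{S:reduce} construct the two modules, and Sect.~\ref{S:bench} discusses other benchmarks.

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the dimension, the initial partition, the ellipticity bounds and fixed parameters, but not on mesh sizes or degrees. The notation $X\eqsim Y$ means $X\lesssim Y\lesssim X$. We abbreviate $|\cdot|_1=|\cdot|_{H^1(\Omega)}$, $|\cdot|_{1,K}=|\cdot|_{H^1(K)}$ and $\|\cdot\|_S=\|\cdot\|_{L^2(S)}$. The $L^2(S)$-projector onto $\PP_k(S)$ is $\Pi^S_k$, and $h_S$ is the diameter of $S$.

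%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The framework}\label{S:frame}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Definitions and assumptions}

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz polyhedron. Let $\cK_0$ be a conforming simplicial partition of $\Omega$ that satisfies the matching condition of \cite{St}. Repeated bisection as in \cite{St}, which is newest vertex bisection for $n=2$, generates a forest $\mathfrak K$ of closed simplices with roots $\cK_0$. A \emph{partition} is the result of finitely many bisections, and $\cK\le\cK'$ means that $\cK'$ refines $\cK$. We use the following facts from \cite{St}; see also \cite{BDD} for $n=2$.
\begin{itemize}
\item[(B1)] The simplices in $\mathfrak K$ are uniformly shape regular.
\item[(B2)] For each $\ell$, the partition $\cK^{(\ell)}$ into all simplices of generation $\ell$ is conforming.
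\item[(B3)] If $\cK$ is conforming and $K\in\cK$, there is a smallest conforming refinement of $\cK$ in which $K$ is bisected, and it is computable in linear time. After $j$ such steps from $\cK_0$, the number of elements is at most $\#\cK_0+Cj$.
\end{itemize}

Given $f\in L^2(\Omega)$ and $g\in L^2(\Omega)^n$, we seek $u\in V:=H^1_0(\Omega)$ with
\[
a(u,v):=(A\nabla u,\nabla v)=(f,v)+(g,\nabla v)\qquad\forall v\in V .
\]
The matrix $A$ is symmetric, has eigenvalues in $[\alpha_*,\alpha^*]\subset(0,\infty)$, and is uniformly continuous in the interior of each $K\in\cK_0$. We set $\nrm v\nrm^2=a(v,v)$. We choose matrices $A_m$, of degree at most $m$ on each $K\in\cK_0$, such that $\kappa_m:=\|A-A_m\|_{L^\infty(\Omega)}\to0$.

An \emph{$hp$-element} is a pair $D=(K,p)$ with $K\in\mathfrak K$ and $p\ge1$. An \emph{$hp$-partition} $\cD$ consists of a partition $\cK$ and a degree $p_K$ for each $K\in\cK$. We denote the set of $hp$-partitions by $\DD$, and the subset with conforming $\cK$ by $\DD^c$. As in \cite{CNSV}, the cardinality is
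\[
\#\cD:=\sum_{K\in\cK}d(p_K),\qquad d(p):=\binom{n+p-1}{n}\eqsim p^n .
\]
For $\cD\in\DD^c$, let $V^c_\cD=\{v\in V: v|_K\in\PP_{p_K}(K)\ \forall K\in\cK\}$, and let $u_\cD\in V^c_\cD$ be the Galerkin solution. Note that $\dim V^c_\cD\le(n+1)\#\cD$.

For parameters $\delta\in(0,1)$ and $m\ge0$, and for $D=(K,p)$, we define
\begin{align*}
e_D(v)&:=\min_{\varphi\in\PP_p(K)}|v-\varphi|_{1,K}^2,\\
\osc^2_D(v)&:=\frac{h_K^2}{p^2}\big\|(I-\Pi^K_{p+m-1})f\big\|_K^2+\big\|(I-\Pi^K_{p+m-1})\big(g-(A-A_m)\nabla v\big)\big\|_K^2,\\
E_D(v)&:=e_D(v)+\delta^{-1}\osc_D^2(v).
\end{align*}
Summation over $D\in\cD$ gives $e_\cD$, $\osc^2_\cD$ and $E_\cD$. For the Poisson equation in two dimensions, with $g=0$ and $m=0$, this is the functional of \cite[Sect.~5]{CNSV} with $h_K^2$ in place of $|K|$. If $A=A_m$ and $f,g$ are piecewise polynomials of degree at most $m$ on $\cK_0$, the oscillation vanishes.

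All three functionals are nonincreasing under bisection and under raising of degrees. They tend to zero as the degrees on $\cK_0$ tend to infinity. By the triangle inequality,
\begin{equation}\label{lip}
|\osc_\cD(v)-\osc_\cD(w)|\le\kappa_m|v-w|_1,\qquad
|E_\cD(v)^{\frac12}-E_\cD(w)^{\frac12}|\le2|v-w|_1,
\end{equation}
where the second bound assumes $\kappa_m^2\le\delta$. Our benchmark is
\[
N(\eps):=\min\{\#\cD:\cD\in\DD^c,\ E_\cD(u)^{\frac12}\le\eps\}.
\]
Since $e_\cD(u)\le|u-u_\cD|_1^2$, it is at least as demanding as the benchmark defined with the Galerkin error in place of the broken error.

\subsection{The $hp$-adaptive finite element method}

Fix $B>1$ and set $b:=\sqrt{1-1/B}$. The two modules have the following properties, which are proved in Theorem~\ref{T:nearbest} and Proposition~\ref{P:reduce}.

\begin{itemize}
\item $\cD:=$ \Nearbest$(\eps,v)$ returns $\cD\in\DD^c$ with $E_\cD(v)^{\frac12}\le\eps$. Moreover, $\#\cD\le B\#\widehat\cD$ for every $\widehat\cD\in\DD^c$ with $E_{\widehat\cD}(v)^{\frac12}\le b\eps$.

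\item $[\bar\cD,\bar u]:=$ \Reduce$(\cD)$ raises the degrees of $\cD\in\DD^c$ to obtain $\bar\cD$, and computes $\bar u=u_{\bar\cD}$. There are $C_1,\kappa_*>0$, depending only on $\cK_0$, $\alpha_*$ and $\alpha^*$, such that for $\kappa_m\le\kappa_*$
\begin{equation}\label{reduce}
|u-\bar u|_1\le C_1\sqrt\delta\,E_\cD(u)^{\frac12},\qquad \#\bar\cD\le C_2\#\cD .
\end{equation}
The constant $C_2$ depends in addition on $\delta$ and $m$.
\end{itemize}

\begin{algo}
\> \Afem$(\eps_0)$\\
\>\> \% Input: $\eps_0>0$ with $|u|_1\le\eps_0$.\\
\>\> \% Parameters: $\omega=3/b$; $\delta$ with $C_1\sqrt\delta(\omega+2)\le\frac12$; $m$ with $\kappa_m\le\min\{\kappa_*,\sqrt\delta\}$.\\
\>\> $\bar u_0:=0$\\
\>\> {\tt for} $i=1,2,\dots$ {\tt do}\\
\>\>\> $\cD_i:=$ \Nearbest$(\omega\eps_{i-1},\bar u_{i-1})$\\
\>\>\> $[\bar\cD_i,\bar u_i]:=$ \Reduce$(\cD_i)$\\
\>\>\> $\eps_i:=\eps_{i-1}/2$\\
\>\> {\tt end do}
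\end{algo}

\begin{theorem}[convergence and instance optimality]\label{T:main}
For every $n\ge2$ and $i\ge1$, the partitions $\cD_i$ and $\bar\cD_i$ are conforming, and
\begin{gather}
|u-\bar u_i|_1\le\eps_i,\qquad E_{\cD_i}(u)^{\frac12}\le(\omega+2)\eps_{i-1},\label{main1}\\
\#\cD_i\le B\,N(\eps_{i-1}),\qquad \#\bar\cD_i\le C_2B\,N(\eps_{i-1}).\label{main2}
\end{gather}
With $N=N(\eps_{i-1})+1$, the $i$th iteration consists of one Galerkin solve on $\bar\cD_i$, $\cO(N^{1+1/n}\log N)$ evaluations of local functionals, and $\cO(N^2\log N)$ further operations.
\end{theorem}

\begin{proof}
We argue as in \cite[Theorem 2.1]{CNSV}. Suppose that $|u-\bar u_{i-1}|_1\le\eps_{i-1}$, which holds for $i=1$. Then \eqref{lip} gives the second bound in \eqref{main1}. By \eqref{reduce} and the choice of $\delta$, we get $|u-\bar u_i|_1\le\eps_{i-1}/2$, which closes the induction.

If $\widehat\cD\in\DD^c$ satisfies $E_{\widehat\cD}(u)^{1/2}\le\eps_{i-1}$, then $E_{\widehat\cD}(\bar u_{i-1})^{1/2}\le3\eps_{i-1}=b\omega\eps_{i-1}$ by \eqref{lip}. Hence $\#\cD_i\le B\#\widehat\cD$, and \eqref{main2} follows from \eqref{reduce}. The operation count is that of Theorem~\ref{T:nearbest}.
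\end{proof}

\begin{remark}[decay rates]
Every $\cD\in\DD^c$ with $\#\cD<\#\bar\cD_i/(C_2B)$ has $E_\cD(u)^{1/2}>\eps_{i-1}$, and therefore
\[
|u-\bar u_i|_1\le\tfrac12\big(|u-u_\cD|_1^2+\delta^{-1}\osc_\cD^2(u)\big)^{\frac12}.
\]
Thus the Galerkin solutions attain every algebraic rate that conforming partitions allow. They also attain every such exponential rate $e^{-\eta N^\tau}$, with the same $\tau$ and a smaller $\eta$.
\end{remark}

\begin{remark}[complexity]
Suppose that integrating products of data and polynomials over a simplex has a cost polynomial in the degree. Since $\#\bar\cD_{i-1}\lesssim N(\eps_{i-1})$, the $i$th iteration then has a cost polynomial in $N(\eps_{i-1})$. In the case of exponential decay, the total work to reach a tolerance $\eps$ is polynomial in $\log(1/\eps)$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The module \Nearbest}\label{S:nearbest}
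%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first minimize an additive integer cost over all conforming partitions. We then choose the cost so that it accounts for both the error and the degrees.

\subsection{Conforming partitions as cuts}

Let $z(K)$ be the midpoint of the edge along which $K\in\mathfrak K$ is bisected. A partition $\cK$ is determined by the set $I(\cK)$ of simplices that were bisected to obtain it. The following description of conformity is familiar, in particular for $n=2$ \cite{DKS,BFV}.

\begin{lemma}\label{L:conf}
A partition $\cK$ is conforming if and only if $K\in I(\cK)$ and $z(K')=z(K)$ imply $K'\in I(\cK)$.
\end{lemma}

\begin{proof}
Suppose that $K\in I(\cK)$, $K'\notin I(\cK)$ and $z(K)=z(K')$. This point is a vertex of some element of $\cK$. It also lies in the element of $\cK$ containing $K'$, and is not a vertex of that element. So $\cK$ is not conforming.

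For the converse, let $K$ have generation $\ell$. By (B2), $z(K)$ is a vertex of $\cK^{(\ell+1)}$ but not of $\cK^{(\ell)}$. Consequently every $K'\in\cK^{(\ell)}$ that contains $z(K)$ satisfies $z(K')=z(K)$.

Let $\cK_\ell$ result from bisecting only the members of $I(\cK)$ of generation less than $\ell$, and assume that $\cK_\ell$ is conforming. Let $K\in I(\cK)$ have generation $\ell$. Any $K''\in\cK_\ell$ containing $z(K)$ contains some $K'\in\cK^{(\ell)}$ with $z(K)\in K'$. Then $z(K')=z(K)$, so $K'\in I(\cK)$ and $K''=K'$. Hence $\cK_{\ell+1}$ arises by halving certain edges of $\cK_\ell$, each together with all elements that contain it, and no element is affected twice. This preserves conformity, and the claim follows by induction.
\end{proof}

In particular, if $\cK$ and $\cK'$ are conforming, then so is the partition $\cK\wedge\cK'$ defined by $I(\cK)\cap I(\cK')$.

Let integers $c_K\ge1$ be given for $K\in\mathfrak K$, and set $c(\cK)=\sum_{K\in\cK}c_K$. For a conforming partition $\cK^*$, which represents the explored part of $\mathfrak K$, we define the relaxed costs
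\[
c^*_K:=c_K\quad\text{for }K\in I(\cK^*),\qquad c^*_K:=1\quad\text{for }K\in\cK^* .
\]
We associate a network with $\cK^*$. Its nodes are a source $\mathsf s$, a sink $\mathsf t$, and the points $z(K)$ with $K\in I(\cK^*)$. Each $K\in I(\cK^*)\cup\cK^*$ is an arc of capacity $c^*_K$:
\begin{itemize}
\item it starts at $\mathsf s$ if $K$ is a root, and otherwise at the point $z$ of the parent of $K$;
\item it ends at $\mathsf t$ if $K\in\cK^*$, and otherwise at $z(K)$.
\end{itemize}
For each $K\in I(\cK^*)$ we add the reverse arc, with infinite capacity.

A cut is a set $S$ of nodes with $\mathsf s\in S$ and $\mathsf t\notin S$. Its capacity is finite exactly when $\{K\in I(\cK^*):z(K)\in S\}$ is closed under taking parents. By Lemma~\ref{L:conf}, the sets obtained in this way are precisely the sets $I(\cK)$ with $\cK\le\cK^*$ conforming. The arcs leaving $S$ are then the elements of $\cK$, so the capacity of $S$ is $c^*(\cK)$.

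We recall the following from \cite{FF}. The minimal capacity of a cut equals the maximal value of a flow. An integer flow that is not maximal can be increased by one unit through a search of the residual network, in linear time. For a maximal flow, the nodes reachable from $\mathsf s$ in the residual network form a minimum cut that is contained in every minimum cut. Thus $c^*$ has a \emph{coarsest} minimizer among the conforming $\cK\le\cK^*$.

\begin{algo}
\> \Mincut$(c,N)$\\
\>\> $\cK^*:=\cK_0$\\
\>\> {\tt repeat}\\
\>\>\> let $\Phi$ be the minimum of $c^*$ and $\cK$ its coarsest minimizer\\
\>\>\> {\tt if} $\Phi>N$ {\tt then return} failure\\
\>\>\> {\tt if} $c_K=1$ for all $K\in\cK\cap\cK^*$ {\tt then return} $\cK$\\
\>\>\> pick $K^\circ\in\cK\cap\cK^*$ with $c_{K^\circ}\ge2$\\
\>\>\> replace $\cK^*$ by its smallest conforming refinement in which $K^\circ$ is bisected\\
\>\> {\tt end repeat}
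\end{algo}

\begin{proposition}\label{P:mincut}
If the minimum of $c$ over all conforming partitions is at most $N$, then \Mincut returns a minimizer. Otherwise it returns failure. It needs $\cO(N)$ values $c_K$ and $\cO(N^2)$ operations.
\end{proposition}

\begin{proof}
Let $\widehat\cK$ be conforming. An element of $\widehat\cK\wedge\cK^*$ either belongs to $\widehat\cK\cap I(\cK^*)$, where $c^*=c$, or belongs to $\cK^*$. In the second case it has relaxed cost $1$ and is a union of elements of $\widehat\cK$. Hence
\begin{equation}\label{relax}
\Phi\le c^*(\widehat\cK\wedge\cK^*)\le c(\widehat\cK).
\end{equation}
So failure is reported only if the minimum exceeds $N$. A returned partition has $c(\cK)=\Phi\le N$, and is therefore a minimizer.

We claim that each refinement increases $\Phi$ by at least one. Let $\cK^{**}$ be the new explored partition, with relaxed costs $c^{**}$, and let $\widehat\cK\le\cK^{**}$ be conforming. The argument for \eqref{relax} gives
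\[
c^*(\widehat\cK\wedge\cK^*)\le c^{**}(\widehat\cK).
\]
If $\widehat\cK\wedge\cK^*$ does not minimize $c^*$, the left-hand side is at least $\Phi+1$. If it does, then $\cK\le\widehat\cK\wedge\cK^*\le\cK^*$, so $K^\circ\in\widehat\cK\wedge\cK^*$. This simplex contributes $1$ on the left. It contributes at least $2$ on the right, because either it is subdivided in $\widehat\cK$ or it has cost $c^{**}_{K^\circ}=c_{K^\circ}\ge2$. This proves the claim.

There are thus at most $N$ refinements. By (B3), all networks have $\cO(N)$ nodes and arcs. An integer flow can be carried over to the next network: a unit on an arc $K\in\cK^*$ is continued along a chain of descendants of $K$ down to $\cK^{**}$. These chains have no arc in common, and all capacities are at least $1$. We stop augmenting once the value exceeds $N$. The whole run then needs at most $N+1$ successful and $N+1$ unsuccessful searches, each of cost $\cO(N)$.
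\end{proof}

\subsection{Near-best conforming $hp$-partitions}

Given $\eps$, $v$ and an integer $N\ge1$, we set
\begin{equation}\label{cost}
c_K:=\min\Big\{N+1,\ \min_{p\ge1}\Big(d(p)+\big\lfloor N\eps^{-2}E_{(K,p)}(v)\big\rfloor\Big)\Big\}.
\end{equation}
Only the $\cO(N^{1/n})$ degrees with $d(p)\le N$ have to be inspected. We call $N$ \emph{successful} if \Mincut$(c,N)$ returns a partition. In that case we equip its elements with degrees that attain the minimum in \eqref{cost}, and call the result $\cD(N)$.

The module \Nearbest tries $N=1,2,4,\dots$ until it succeeds. By binary search it then finds a successful $N$ such that $N=1$ or $N-1$ is unsuccessful. It returns $\cD(N)$.

\begin{theorem}[near-best conforming partitions]\label{T:nearbest}
Let $B>1$ and $b=\sqrt{1-1/B}$. Let $\widehat N$ be the least cardinality of a partition $\widehat\cD\in\DD^c$ with $E_{\widehat\cD}(v)^{1/2}\le b\eps$. Then the output $\cD\in\DD^c$ of \Nearbest$(\eps,v)$ satisfies
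\[
E_\cD(v)^{\frac12}\le\eps,\qquad\#\cD\le B\widehat N .
\]
It is obtained with $\cO(\widehat N^{1+1/n}\log(1+\widehat N))$ evaluations of local functionals and $\cO(\widehat N^2\log(1+\widehat N))$ further operations.
\end{theorem}

\begin{proof}
Let $N$ be successful, and let $\cK$ be the returned partition. Then $\#\cD(N)\le c(\cK)\le N$. Since $d(p)\ge1$, we have $N\eps^{-2}E_{(K,p_K)}(v)\le c_K$ for $K\in\cK$. Summing gives $E_{\cD(N)}(v)\le\eps^2$.

Every $N\ge\lfloor B\widehat N\rfloor$ is successful. Indeed, the partition underlying $\widehat\cD$ has an integer cost that is at most
\[
\widehat N+b^2N=N+\widehat N-N/B<N+1 .
\]
Hence the final $N$ is at most $B\widehat N$. The search tests $\cO(\log(1+\widehat N))$ values, none of them larger than $2B\widehat N$, and Proposition~\ref{P:mincut} gives the cost.
\end{proof}

The proof applies to any nonnegative local functional for which $\widehat N$ is finite. Unlike \cite{Bi,BFV}, it does not use subadditivity.

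%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The module \Reduce}\label{S:reduce}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $\lambda\in(1,2]$. For $\cD\in\DD^c$ with partition $\cK$, let $\cD^+$ have the same partition and the degrees
\[
p_K^+:=\lfloor\lambda\bar p_K\rfloor+n^2+3,\qquad \bar p_K:=\max\{p_{K'}:K'\in\cK,\ K'\cap K\neq\emptyset\}.
\]
Each element touches a bounded number of others, so
\begin{equation}\label{card}
\#\cD^+\lesssim\sum_{K\in\cK}\bar p_K^{\,n}\lesssim\#\cD .
\end{equation}
The main work of this section is to prove the following result. It uses only conformity and shape regularity of $\cK$.

\begin{theorem}[$p$-robust interpolation]\label{T:fortin}
For every $\cD\in\DD^c$ there is a linear map $\cF:V\to V^c_{\cD^+}$ such that, for all $v\in V$ and $K\in\cK$,
\begin{gather}
v-\cF v\perp\PP_{p_K}(K),\qquad\nabla(v-\cF v)\perp\PP_{p_K}(K)^n\qquad\text{in }L^2(K),\label{moments}\\
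|v-\cF v|_{1,K}^2\lesssim\sum_{K'\cap K\ne\emptyset}e_{(K',p_{K'})}(v).\label{localbest}
\end{gather}
\end{theorem}

By \eqref{localbest}, the best conforming error on $\cD^+$ is bounded by the broken error on $\cD$. Bounds of this type originate with Veeser \cite{Ve}.

We shall construct a broken approximation whose jumps are of order $p^{-1}$ in $L^2$. Such jumps can be removed within layers of width $p^{-2}$, where inverse inequalities lose nothing.

\subsection{Averaged projections on a simplex}

In this subsection $K$ is a shape regular simplex of any dimension $n\ge1$. It has diameter $h$, vertices $x_0,\dots,x_n$ and barycentric coordinates $\phi_0,\dots,\phi_n$. Let $F$ be the facet opposite to $x_0$, and let $H\eqsim h$ be the corresponding height. We write $\Pi_k=\Pi^K_k$ and $\Delta_k=\Pi_k-\Pi_{k-1}$, with $\Pi_{-1}=0$. The range of $\Delta_k$ is denoted by $W_k$.

For $\varphi\in\PP_k(K)$ and $k\ge1$, we have the classical inverse inequalities \cite{WH,Di}
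\begin{equation}\label{inverse}
\|\varphi\|_F\lesssim k\,h^{-\frac12}\|\varphi\|_K,\qquad|\varphi|_{1,K}\lesssim k^2h^{-1}\|\varphi\|_K .
\end{equation}
The members of $W_k$ are eigenfunctions, with eigenvalue $k(k+n)$, of the quadratic form in the middle of the next display \cite{BS}. Bessel's inequality therefore gives, for $v\in H^1(K)$,
\begin{equation}\label{legendre}
\sum_{k\ge0}k(k+n)\|\Delta_kv\|_K^2\le\sum_{i<j}\int_K\phi_i\phi_j\,|(x_i-x_j)\cdot\nabla v|^2\le h^2|v|_{1,K}^2 .
\end{equation}
In particular, $\|v-\Pi_{p-1}v\|_K\le\frac hp|v|_{1,K}$.

Traces of a single projection $\Pi_kv$ have been studied in \cite{Ch,MW}. We need an estimate for all $k$ at once.

\begin{lemma}[square function estimate]\label{L:square}
For $v\in H^1(K)$, let $r^F_k:=\Pi_k^F(v|_F)-(\Pi_kv)|_F$. Then
\[
\sum_{k\ge0}(n+2k)\|r_k^F\|_F^2\lesssim h\,|v|_{1,K}^2 .
\]
\end{lemma}

\begin{proof}
Let $Y=(x-x_0)\cdot\nabla$. The normal component of $x-x_0$ equals $H$ on $F$ and vanishes on the other facets. Hence
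\begin{equation}\label{div}
H\int_Fw=\int_K(nw+Yw).
\end{equation}
For $\psi\in\PP_k$ we have $Y\psi-k\psi\in\PP_{k-1}$. Taking $w=\varphi^2$ with $\varphi\in W_k$, we obtain
\begin{equation}\label{iso}
H\|\varphi\|_F^2=(n+2k)\|\varphi\|_K^2 ;
\end{equation}
for triangles this identity also appears in \cite{DL}. Since $\dim W_k=\dim\PP_k(F)$, restriction to $F$ maps $W_k$ onto $\PP_k(F)$.

Choose $\varphi\in W_k$ with $\varphi|_F=r^F_k$, and apply \eqref{div} to $w=\varphi(v-\Pi_kv)$. The function $v-\Pi_kv$ is orthogonal to $n\varphi+Y\varphi$, and $(\varphi,Y\Pi_kv)_K=k(\varphi,v)_K$. Therefore
\[
H\|r^F_k\|_F^2=\big(\varphi,Y(v-\Pi_kv)\big)_K=\big(\varphi,\Delta_kYv-k\Delta_kv\big)_K .
\]
With \eqref{iso}, this gives
\[
H(n+2k)\|r^F_k\|_F^2\le\|\Delta_kYv-k\Delta_kv\|_K^2 .
\]
We sum over $k$, and use $\|Yv\|_K\le h|v|_{1,K}$ and \eqref{legendre}.
\end{proof}

For integers $p,L\ge1$ and a simplex $S$, consider the de la Vall\'ee Poussin mean
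\[
P^S=P^S_{p,L}:=\frac1L\sum_{k=p}^{p+L-1}\Pi^S_k .
\]
It is a contraction in $L^2(S)$, it reproduces $\PP_p(S)$, and $\Pi_p^SP^S=\Pi_p^S$.

\begin{lemma}\label{L:mean}
Let $\theta p\le L\le2p$ for a fixed $\theta>0$. Then, for $v\in H^1(K)$ and every facet $F$,
\[
|v-P^Kv|_{1,K}+p\,h^{-\frac12}\big\|P^F(v|_F)-(P^Kv)|_F\big\|_F\lesssim e_{(K,p)}(v)^{\frac12}.
\]
\end{lemma}

\begin{proof}
The left-hand side does not change if a member of $\PP_p(K)$ is subtracted from $v$. So it suffices to bound it by $|v|_{1,K}$. The Cauchy--Schwarz inequality and Lemma~\ref{L:square} give
\begin{equation}\label{avg}
\frac1L\sum_{k=p}^{p+L-1}\|r^F_k\|_F\lesssim(Lp)^{-\frac12}h^{\frac12}|v|_{1,K}\lesssim p^{-1}h^{\frac12}|v|_{1,K},
\end{equation}
which bounds the second term.

Let $\psi=\nabla\Pi_kv\in\PP_{k-1}(K)^n$, and let $\nu$ be the outer normal. Integration by parts shows that
\[
\|\psi\|_K^2=(\nabla v,\psi)_K-\sum_F\int_Fr_k^F\,\psi\cdot\nu .
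\]
By \eqref{inverse}, $|\Pi_kv|_{1,K}\le|v|_{1,K}+Ckh^{-1/2}\sum_F\|r_k^F\|_F$. We average this over $k$, noting that $k\le3p$, and apply \eqref{avg}.
\end{proof}

\subsection{Corrections in thin layers}

Let $\cK$ be conforming, with hat functions $\phi_z$. By a \emph{face} we mean a subsimplex of an element, of dimension at most $n-1$. With the Chebyshev polynomial $T_L$, we define
\[
\beta(s):=\frac{1-T_L(s)}{L^2(1-s)}\in\PP_{L-1},\qquad\text{so that}\quad\beta(\cos t)=\frac1{L^2}\sum_{i,j=1}^L\cos\big((i-j)t\big).
\]
Then $\beta(1)=1$, and for $s\in[0,1)$
\begin{equation}\label{beta}
0\le\beta(s)\le\min\Big\{1,\frac2{L^2(1-s)}\Big\},\qquad
1-\beta(s)\gtrsim\min\{1,L^2(1-s)\}\quad\text{if }L\ge2 .
\end{equation}
The last bound follows from the preceding one when $L^2(1-s)\ge4$. Otherwise $s=\cos t$ with $0\le Lt\le\sqrt2\pi$, and it follows from $1-\cos((i-j)t)\gtrsim(i-j)^2t^2$.

Let $\sigma$ be a face and $k\ge1$. Let $\varphi\in\PP_k(\sigma)$ vanish on $\partial\sigma$, which is no condition if $\sigma$ is a vertex. Write $\varphi=G((\phi_z)_{z\in\sigma})$, where $z$ runs over the vertices of $\sigma$ and $G$ is homogeneous of degree $k$. Then $G$ vanishes whenever one of its arguments does. We define on $\Omega$
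\[
X_\sigma\varphi:=\beta\Big(\sum_{z\in\sigma}\phi_z\Big)^nG\big((\phi_z)_{z\in\sigma}\big).
\]
This is a continuous piecewise polynomial of degree at most $k+n(L-1)$. It equals $\varphi$ on $\sigma$, and it vanishes on every element or face that does not contain $\sigma$.

Let $K\supset\sigma$ and $j=n-\dim\sigma$. Write $x\in K$ as $x=sy+(1-s)y'$, with $y\in\sigma$ and $y'$ in the opposite face. Then $X_\sigma\varphi(x)=\beta(s)^ns^k\varphi(y)$, and the Jacobian is proportional to $s^{n-j}(1-s)^{j-1}$. By \eqref{beta},
\begin{equation}\label{ext}
\|X_\sigma\varphi\|_K^2\lesssim h_K^j\|\varphi\|_\sigma^2\int_0^1\beta(s)^{2n}(1-s)^{j-1}\,ds\lesssim(h_KL^{-2})^j\|\varphi\|_\sigma^2 .
\end{equation}

For $\cS\subset\cK$, let $\Omega_\cS$ be the interior of the union of its elements. For a piecewise polynomial $w$ on $\cS$, extended by zero to $\mathbb R^n$, we set
\[
J(w)^2:=\sum_Fh_F^{-1}\|[w]\|_F^2 .
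\]
The sum runs over all facets of elements of $\cS$, and $[w]$ is the jump.

\begin{lemma}[removal of jumps]\label{L:jumps}
Let $w|_K\in\PP_{k_K}(K)$ with $1\le k_K\le k$ for $K\in\cS$, and let $1\le L\le k$. There is a continuous function $w'$, depending linearly on $w$ and vanishing outside $\Omega_\cS$, such that $w'|_K\in\PP_{k_K+n^2(L-1)}(K)$ and
\[
\sum_{K\in\cS}h_K^{-2}\|w-w'\|_K^2\lesssim(k/L)^{n(n+1)}\,k^{-2}J(w)^2 .
\]
\end{lemma}

\begin{proof}
We construct $w^0=w,w^1,\dots,w^n=w'$ with the following properties. The function $w^i$ has degree at most $k_K+in(L-1)\lesssim k$ on $K$. Its traces from the elements of $\cS$ agree on every face of dimension less than $i$, and they vanish if that face lies in $\partial\Omega_\cS$.

Let $\sigma$ be a face of dimension $i$ of some $K\in\cS$. If $\sigma\subset\partial\Omega_\cS$, put $w_\sigma=0$. Otherwise let $w_\sigma$ be the trace of $w^i$ from an element $K_\sigma\in\cS$ that contains $\sigma$ and has the smallest degree bound $k_{K_\sigma}$. The polynomial $\varphi_{K,\sigma}=(w^i|_K)|_\sigma-w_\sigma$ has degree at most $k_K+in(L-1)$ and vanishes on $\partial\sigma$. Hence
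\[
w^{i+1}|_K:=w^i|_K-\sum_{\sigma\subset K,\ \dim\sigma=i}(X_\sigma\varphi_{K,\sigma})|_K
\]
has the required properties.

To estimate the correction, take a small ball around a relative interior point of $\sigma$. It meets only faces that contain $\sigma$, and it remains connected when the faces of dimension at most $n-2$ are removed. So we can pass from $K$ to $K_\sigma$, or to the exterior of $\Omega_\cS$ if $\sigma\subset\partial\Omega_\cS$, by crossing facets that contain $\sigma$. Thus $\varphi_{K,\sigma}$ is a signed sum of a bounded number of jumps, restricted to $\sigma$. With $j=n-i$, we apply the trace inequality in \eqref{inverse} $j-1$ times and get
\[
\|\varphi_{K,\sigma}\|_\sigma^2\lesssim(k^2/h_K)^{j-1}\sum_{F\supset\sigma}\|[w^i]\|_F^2 .
\]
By \eqref{ext}, and then by \eqref{inverse} again,
\[
\sum_{K\in\cS}h_K^{-2}\|w^{i+1}-w^i\|_K^2\lesssim(k/L)^{2j}k^{-2}J(w^i)^2,\qquad J(w^{i+1})^2\lesssim(k/L)^{2j}J(w^i)^2 .
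\]
The claim follows because $\sum_{j=1}^n2j=n(n+1)$.
\end{proof}

\begin{lemma}[bubbles with given moments]\label{L:bubble}
Let $S$ be an element or a facet, and let $L\ge\max\{2,\theta p\}$ for a fixed $\theta>0$. For $\psi\in\PP_p(S)$ there is a polynomial $\chi$ of degree at most $p+(\dim S+1)(L-1)$, depending linearly on $\psi$, with
\[
\chi|_{\partial S}=0,\qquad\Pi_p^S\chi=\psi,\qquad\|\chi\|_S\lesssim\|\psi\|_S .
\]
\end{lemma}

\begin{proof}
Let $\rho=\prod_i(1-\beta(1-\phi_i))$, where the $\phi_i$ are the barycentric coordinates of $S$. Then $0\le\rho\le1$ and $\rho|_{\partial S}=0$.

Let $\varphi\in\PP_p(S)$ and $t_0\le\frac12$. We apply the trace inequality in \eqref{inverse} on the simplices $\{\phi_i\ge t\}$ and integrate over $0\le t\le t_0$. This gives
\[
\int_{\{\phi_i<t_0\}}\varphi^2\lesssim p^2t_0\|\varphi\|_S^2 .
\]
So for $t_0=c/p^2$ with $c$ small, the set $\{\min_i\phi_i\ge t_0\}$ carries at least half of $\|\varphi\|_S^2$. On this set $\rho\gtrsim1$ by \eqref{beta}. Hence $\varphi\mapsto\Pi_p^S(\rho\varphi)$ is uniformly coercive on $\PP_p(S)$. We solve $\Pi_p^S(\rho\varphi)=\psi$ and take $\chi=\rho\varphi$.
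\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fortin}]
Fix a vertex $z$, and let $\cS$ be the set of elements containing $z$. We put
\[
v_z=\phi_zv,\qquad p=1+\max_{K\in\cS}p_K,\qquad\theta=\frac{\lambda-1}{n^2+1},\qquad L=\lceil\theta p\rceil+1,\qquad\eta^2=\sum_{K\in\cS}e_{(K,p_K)}(v).
\]
Then $\max\{2,\theta p\}\le L\le2p$. By scaling we may assume that $h_K\eqsim1$ for $K\in\cS$.

Let $v_K\in\PP_{p_K}(K)$ attain $e_{(K,p_K)}(v)$ and have the same mean as $v$ on $K$. The Poincar\'e inequality gives
\[
e_{(K,p)}(v_z)\le|\phi_z(v-v_K)|_{1,K}^2\lesssim\eta^2 .
\]

\emph{Step 1: broken approximation.} Let $w_0|_K=P^Kv_z$ for $K\in\cS$, where $P^K=P^K_{p,L}$. By Lemma~\ref{L:mean}, $|v_z-w_0|_{1,K}\lesssim\eta$. Moreover, each one-sided trace of $w_0$ on a facet $F$ differs from $P^F(v_z|_F)$ by $\cO(p^{-1}\eta)$ in $L^2(F)$. Since $v_z$ vanishes on $\partial\Omega_\cS$, we obtain $J(w_0)\lesssim p^{-1}\eta$.

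\emph{Step 2: continuity.} Lemma~\ref{L:jumps}, with $k_K=k=p+L-1\eqsim L$, gives a continuous $w_1$ that vanishes outside $\Omega_\cS$ and satisfies $\|w_1-w_0\|_{\Omega_\cS}\lesssim p^{-2}\eta$.

\emph{Step 3: moments on facets.} Let $F$ be a facet shared by two elements of $\cS$. By Step 1, Step 2 and \eqref{inverse},
\[
\|\Pi_p^F(v_z-w_1)\|_F=\|\Pi_p^F(P^Fv_z-w_1)\|_F\lesssim p^{-1}\eta .
\]
Let $\chi_F$ be the bubble of Lemma~\ref{L:bubble} for $\psi=\Pi_p^F(v_z-w_1)$, and set $w_2=w_1+\sum_FX_F\chi_F$. By \eqref{ext}, $\|w_2-w_0\|_{\Omega_\cS}\lesssim p^{-2}\eta$.

\emph{Step 4: moments on elements.} On $K\in\cS$, the polynomial $\Pi_p^K(v_z-w_2)=\Pi_p^K(w_0-w_2)$ has norm $\cO(p^{-2}\eta)$. We add the corresponding bubbles to $w_2$ and call the result $w_z$.

The function $w_z\in V$ vanishes outside $\Omega_\cS$. Its degree is at most
\[
p+(n^2+1)(L-1)\le\lambda p+n^2+1\le\lambda\max_{K\in\cS}p_K+n^2+3,
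\]
so $w_z\in V^c_{\cD^+}$. From $\|w_z-w_0\|_K\lesssim p^{-2}\eta$ and \eqref{inverse} we get $|w_z-w_0|_{1,K}\lesssim\eta$, and hence $|v_z-w_z|_{1,K}\lesssim\eta$.

The difference $v_z-w_z$ is orthogonal to $\PP_p$ on each $K\in\cS$ and on each facet of $K$. Integration by parts shows that its gradient is orthogonal to $\PP_p(K)^n$. Since $v=\sum_zv_z$, where the sum runs over all vertices, $\cF v:=\sum_zw_z$ satisfies \eqref{moments} and \eqref{localbest}.
\end{proof}

\subsection{Saturation and error reduction}

Let $\cR\cD$ be obtained from $\cD\in\DD^c$ by adding $m$ to all degrees and then applying the operation $(\cdot)^+$.

\begin{theorem}[$p$-robust saturation]\label{T:sat}
There are $\gamma\in(0,1)$ and $\kappa_*>0$, depending only on $\lambda$, $\cK_0$, $\alpha_*$ and $\alpha^*$, such that for $\kappa_m\le\kappa_*$ and all $\cD\in\DD^c$
\[
\nrm u-u_{\cR\cD}\nrm^2\le(1-\gamma)\nrm u-u_\cD\nrm^2+\osc_\cD^2(u).
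\]
\end{theorem}

\begin{proof}
Let $\cF$ be the operator of Theorem~\ref{T:fortin} for the degrees $p_K+m$. Set $v=u-u_\cD$ and $\xi=v-\cF v$. Then $|\xi|_1+|\cF v|_1\lesssim|v|_1$, with a constant independent of $m$. By \eqref{moments} and \eqref{legendre}, $\|\xi\|_K\le(h_K/p_K)|\xi|_{1,K}$.

On each $K$, the field $A_m\nabla u_\cD$ has degree at most $p_K+m-1$. Hence \eqref{moments} gives
\[
a(v,\xi)=(f,\xi)+\big(g-(A-A_m)\nabla u_\cD,\nabla\xi\big)\lesssim\osc_\cD(u_\cD)\,|v|_1 .
\]
Since $\cF v\in V^c_{\cR\cD}$, we also have $a(v,\cF v)=a(u_{\cR\cD}-u_\cD,\cF v)$. Adding the two relations and using \eqref{lip}, we find $C_s\ge1$ with
\[
\nrm v\nrm\le C_s\big(\nrm u_{\cR\cD}-u_\cD\nrm+\osc_\cD(u)+\kappa_m|v|_1\big).
\]
For $\kappa_m\le\kappa_*:=\sqrt{\alpha_*}/(2C_s)$, the last term can be absorbed. With $\gamma=1/(8C_s^2)$, we obtain
\[
\gamma\nrm v\nrm^2\le\nrm u_{\cR\cD}-u_\cD\nrm^2+\osc^2_\cD(u).
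\]
The claim follows from $\nrm u-u_{\cR\cD}\nrm^2=\nrm v\nrm^2-\nrm u_{\cR\cD}-u_\cD\nrm^2$.
\end{proof}

For the Poisson equation with uniform degree $p$ and $f$ piecewise in $\PP_{p-1}$, this says that passing to any degree $q\ge\lambda p+n^2+3$ reduces the error by a fixed factor. For $n=2$ that statement is \cite[Theorem 1.1]{DL}, which has a smaller additive constant.

We now fix $\lambda=2$, and choose an integer $M\ge0$ with $(1-\gamma)^M\le\delta$. The module \Reduce returns $\bar\cD:=\cR^{M+1}\cD$ and $\bar u:=u_{\bar\cD}$. The intermediate Galerkin solutions appear only in the analysis.

\begin{proposition}\label{P:reduce}
If $\kappa_m\le\kappa_*$, then \Reduce satisfies \eqref{reduce}.
\end{proposition}

\begin{proof}
By \eqref{localbest}, $\nrm u-u_{\cR\cD}\nrm^2\lesssim e_\cD(u)$. We apply Theorem~\ref{T:sat} $M$ times, noting that the oscillation does not increase. This gives
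\[
\nrm u-\bar u\nrm^2\le(1-\gamma)^M\nrm u-u_{\cR\cD}\nrm^2+\gamma^{-1}\osc_\cD^2(u)\lesssim\delta E_\cD(u),
\]
with a constant independent of $\delta$ and $m$. The bound for $\#\bar\cD$ follows from $M+1$ applications of \eqref{card}.
\end{proof}

This completes the proof of Theorem~\ref{T:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Other benchmarks}\label{S:bench}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The energy error alone}

We now compare with the benchmark
\[
N_0(\eps):=\min\{\#\cD:\cD\in\DD^c,\ |u-u_\cD|_1\le\eps\},
\]
which involves no oscillation. For $n=2$ we first sharpen \eqref{localbest}.

\begin{proposition}\label{P:2d}
Let $n=2$, $\vartheta\in(0,1]$ and $\cD\in\DD^c$. Let $\breve\cD$ have the same partition and the degrees $\breve p_K=\max\{p_K,\lfloor\vartheta\bar p_K\rfloor\}$. Then
\[
\#\breve\cD\le(1+C\vartheta^2)\#\cD,\qquad\min_{w\in V^c_{\breve\cD}}|v-w|_1^2\le C_\vartheta\,e_\cD(v)\quad\forall v\in V,
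\]
where $C$ does not depend on $\vartheta$.
\end{proposition}

If the degrees of touching elements differ by a factor of at most $1/\vartheta$, then $\breve\cD=\cD$. For such partitions, the logarithm in \cite[Theorem 5.1]{CNSV} can therefore be dropped.

\begin{proof}
The first bound follows from $d(\breve p_K)\le d(p_K)+\vartheta^2\bar p_K^2$ and \eqref{card}. For the second, let $w=\cF v$, and let $v_K$ attain $e_{(K,p_K)}(v)$. By \eqref{localbest}, $\sum_K|w-v_K|^2_{1,K}\lesssim e_\cD(v)$. We shall lower the degree of $w$ on each edge.

Let $F$ be an interior edge, identified with $[0,1]$. Let $K=K_F$ be an adjacent triangle with the smaller value $p:=\breve p_K$. Then $\psi_F=(w-v_K)|_F$ has degree at most $q:=2\bar p_K+7$, and $p\le q\lesssim p/\vartheta$. Let $\beta$ be defined with $L=p$, and put $\mu(s)=s\beta(s)\in\PP_p$. By \eqref{beta} and \eqref{inverse}, $\|\mu\|_F\lesssim p^{-1}$ and $|\mu|_{1,F}\lesssim p$. Similarly to \cite[Sect.~2]{DL}, we define for $\psi\in L^2(F)$
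\[
\zeta:=\big(P^F_{q,q}-P^F_{\lceil p/2\rceil,\lfloor p/2\rfloor+1}\big)\psi,\qquad
(T\psi)(s):=\zeta(s)-\zeta(1)\mu(s)-\zeta(0)\mu(1-s).
\]
By \eqref{inverse}, $|\zeta(0)|+|\zeta(1)|\lesssim q\|\psi\|_F$, so $T$ is bounded on $L^2(F)$. Lemma~\ref{L:mean} in dimension one gives
\[
|\zeta|_{1,F}+p\big(|\zeta(0)|+|\zeta(1)|\big)\lesssim|\psi|_{1,F},
\]
so $T:H^1(F)\to H^1_0(F)$ is bounded. By interpolation, $T:H^{1/2}(F)\to H^{1/2}_{00}(F)$ is bounded. These bounds depend only on $\vartheta$. Since $T$ annihilates constants, the trace theorem yields $\|T\psi_F\|_{H^{1/2}_{00}(F)}\lesssim|w-v_K|_{1,K}$. Furthermore $\psi_F-T\psi_F\in\PP_p(F)$, because $P^F_{q,q}\psi_F=\psi_F$.

Define $\tilde w=w-T\psi_F$ on interior edges and $\tilde w=0$ on boundary edges. For every $K\in\cK$, the function $\tilde w-v_K$ is continuous on $\partial K$ and has degree at most $\breve p_K$ on each edge. It satisfies
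\[
|\tilde w-v_K|_{H^{1/2}(\partial K)}\lesssim|w-v_K|_{1,K}+\sum_{F\subset\partial K,\ F\not\subset\partial\Omega}|w-v_{K_F}|_{1,K_F}.
\]
By \cite[Sect.~7]{BCMP}, such a function has an extension in $\PP_{\breve p_K}(K)$ whose $H^1$-seminorm is bounded by its $H^{1/2}(\partial K)$-seminorm, uniformly in the degree. Adding $v_K$ to these extensions gives the required member of $V^c_{\breve\cD}$.
\end{proof}

\begin{theorem}[optimality without oscillation]\label{T:energy}
Let $\eps>0$, and let $\bar u_i$ be an iterate of \Afem with $\eps_i\le\eps$. Let $\cD$ be the output of \Nearbest$(2\eps/b,\bar u_i)$, run with $e_D$ in place of $E_D$. Then
\begin{align}
\#\cD^+&\lesssim N_0(\eps),&|u-u_{\cD^+}|_1&\lesssim\eps,\label{en1}\\
\#\cD&\le B\,N_0(\eps),&|u-u_\cD|_1&\lesssim(\#\cD)^n\eps .\label{en2}
\end{align}
If $n=2$ and $\vartheta$ is chosen with $1+C\vartheta^2\le B$, then
\begin{equation}\label{en3}
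\#\breve\cD\le B^2N_0(\eps),\qquad|u-u_{\breve\cD}|_1\lesssim\eps .
\end{equation}
Here $B>1$ is arbitrary, and the hidden constants depend on $B$.
\end{theorem}

\begin{proof}
If $|u-u_{\widehat\cD}|_1\le\eps$, then $e_{\widehat\cD}(\bar u_i)^{1/2}\le2\eps$. Theorem~\ref{T:nearbest} therefore gives $\#\cD\le BN_0(\eps)$ and $e_\cD(u)^{1/2}\le(2/b+1)\eps$. By C\'ea's lemma, \eqref{en1} follows from \eqref{card} and \eqref{localbest}, and \eqref{en3} follows from Proposition~\ref{P:2d}.

For \eqref{en2}, let $w$ be the broken best approximation of $u$ on $\cD$ with the same elementwise means. The trace and Poincar\'e inequalities give $J(w)^2\lesssim e_\cD(u)$. We apply Lemma~\ref{L:jumps} with $\cS=\cK$, $L=1$ and $k=\max_Kp_K$. It yields $w'\in V^c_\cD$, and by \eqref{inverse}
\[
|u-w'|_1^2\lesssim k^{n^2+n+2}e_\cD(u)\le k^{2n^2}e_\cD(u).
\]
Since $k^n\lesssim\#\cD$, C\'ea's lemma completes the proof.
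\end{proof}

\begin{remark}[exponential decay]
Suppose that the best Galerkin error with $\#\cD\le N$ is $\cO(e^{-\eta N^\tau})$. Then \eqref{en2} gives $|u-u_\cD|_1\lesssim e^{-\tilde\eta(\#\cD)^\tau}$ for every $\tilde\eta<B^{-\tau}\eta$. So in every dimension, conforming Galerkin solutions attain an exponent arbitrarily close to the optimal one. We do not know whether \eqref{en3} can be achieved in polynomial time for $n\ge3$. Note also that the work to compute $\bar u_i$ is still governed by $N$ rather than $N_0$.
\end{remark}

\subsection{Nonconforming partitions}

Let $N^{\rm nc}(\eps)$ be defined like $N(\eps)$, with $\DD$ in place of $\DD^c$. This is the benchmark of \cite{CNSV}. Since $E$ is monotone under refinement, Binev's algorithm can be applied to $\bar u_i$ as in \cite[Sect.~3]{CNSV}. The proof of Theorem~\ref{T:main} then gives possibly nonconforming partitions with error $\cO(\eps_i)$ and cardinality at most $BN^{\rm nc}(\eps_i)$. This is the conclusion of \cite[Theorem 2.1]{CNSV}, now for all $n$.

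By (B3), the conforming completion of $\cD\in\DD$ has $\cO(\#\cD)$ elements, and each of them has $d(p_K)\le\#\cD$. Hence
\[
N(\eps)\lesssim N^{\rm nc}(\eps)^2,
\]
so our Galerkin spaces are at most quadratic in that benchmark. No method that works with $\DD^c$ can do better in general.

\begin{proposition}\label{P:gap}
Let $A=A_m=I$, $f=0$ and $\#\cK_0\ge2$. For arbitrarily large $N$ there are $g$ and $\eps>0$ such that $N^{\rm nc}(\eps)\lesssim N$, whereas every $\widehat\cD\in\DD^c$ with $e_{\widehat\cD}(u)^{1/2}\le\eps$ has $\#\widehat\cD\gtrsim N^2$.
\end{proposition}

\begin{proof}
Let $K_1,K_2\in\cK_0$ share a facet $F$. Let $\cM_\ell$ be the set of descendants of $K_2$ of generation $\ell$ that have a facet in $F$. By (B1), $N:=\#\cM_\ell\eqsim2^{\ell(n-1)/n}$. The parents of the members of $\cM_\ell$ lie in $\cM_{\ell-1}$. So the coarsest partition containing $\cM_\ell$ has $\cO(N)$ elements, and $K_1$ is one of them.

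Choose $p\ge n+1$ with $d(p)\eqsim N$. On $K_1$, let $u$ be a polynomial of exact degree $p$ that vanishes on $\partial K_1$. On each $K\in\cM_\ell$, let $u$ be the product of the barycentric coordinates. Let $u=0$ elsewhere, and set $g=\nabla u$. With degree $p$ on $K_1$ and degree $n+1$ elsewhere, we obtain $\cD\in\DD$ with $E_\cD(u)=0$ and $\#\cD\lesssim N$.

Now let $\widehat\cD\in\DD^c$ satisfy $e_{\widehat\cD}(u)=0$. None of its elements properly contains a $K\in\cM_\ell$, because the polynomial $u|_K$ changes sign across the facets of $K$, while $u\ge0$ on $K_2$. Thus $F$ is divided into at least $N$ facets. By conformity, $K_1$ contains at least $N$ elements, each of degree at least $p$. Hence $\#\widehat\cD\ge Nd(p)\gtrsim N^2$. Only finitely many $hp$-partitions have cardinality less than $Nd(p)$, so the same bound holds for all sufficiently small $\eps>0$.
\end{proof}

\begin{thebibliography}{99}\small

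\bibitem{BCMP} I.~Babu\v ska, A.~Craig, J.~Mandel, and J.~Pitk\"aranta. Efficient preconditioning for the $p$-version finite element method in two dimensions. \emph{SIAM J. Numer. Anal.} 28 (1991), 624--661.

\bibitem{Bi} P.~Binev. Tree approximation for $hp$-adaptivity. \emph{SIAM J. Numer. Anal.} 56 (2018), 3346--3357.

\bibitem{BDD} P.~Binev, W.~Dahmen, and R.~DeVore. Adaptive finite element methods with convergence rates. \emph{Numer. Math.} 97 (2004), 219--268.

\bibitem{BFV} P.~Binev, F.~Fierro, and A.~Veeser. Near-best adaptive approximation on conforming meshes. arXiv:1912.13437.

\bibitem{BS} D.~Braess and C.~Schwab. Approximation on simplices with respect to weighted Sobolev norms. \emph{J. Approx. Theory} 103 (2000), 329--337.

\bibitem{CNSV} C.~Canuto, R.~H. Nochetto, R.~Stevenson, and M.~Verani. Convergence and optimality of $hp$-AFEM. \emph{Numer. Math.} 135 (2017), 1073--1119. Numbering refers to arXiv:1503.03996.

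\bibitem{CNSV17} C.~Canuto, R.~H. Nochetto, R.~Stevenson, and M.~Verani. On $p$-robust saturation for $hp$-AFEM. \emph{Comput. Math. Appl.} 73 (2017), 2004--2022.

\bibitem{CNSV19} C.~Canuto, R.~H. Nochetto, R.~Stevenson, and M.~Verani. A saturation property for the spectral-Galerkin approximation of a Dirichlet problem in a square. \emph{ESAIM Math. Model. Numer. Anal.} 53 (2019), 987--1003.

\bibitem{CDGV} T.~Chaumont-Frelet, Z.~Dong, G.~Gantner, and M.~Vohral\'ik. On $p$-robust convergence and optimality of adaptive FEM driven by equilibrated-flux estimators. arXiv:2603.08887.

\bibitem{Ch} A.~Chernov. Optimal convergence estimates for the trace of the polynomial $L^2$-projection operator on a simplex. \emph{Math. Comp.} 81 (2012), 765--787.

\bibitem{CLG} P.~A. Chou, T.~Lookabaugh, and R.~M. Gray. Optimal pruning with applications to tree-structured source coding and modeling. \emph{IEEE Trans. Inform. Theory} 35 (1989), 299--315.

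\bibitem{DKS} L.~Diening, C.~Kreuzer, and R.~Stevenson. Instance optimality of the adaptive maximum strategy. \emph{Found. Comput. Math.} 16 (2016), 33--68.

\bibitem{DL} K.~Ding and Y.~Li. Polynomial-degree-robust saturation on triangular meshes. arXiv:2611.34233.

\bibitem{Di} Z.~Ditzian. Multivariate Bernstein and Markov inequalities. \emph{J. Approx. Theory} 70 (1992), 273--283.

\bibitem{EV} A.~Ern and M.~Vohral\'ik. Stable broken $H^1$ and $H(\mathrm{div})$ polynomial extensions for polynomial-degree-robust potential and flux reconstruction in three space dimensions. \emph{Math. Comp.} 89 (2020), 551--594.

\bibitem{FF} L.~R. Ford and D.~R. Fulkerson. \emph{Flows in Networks}. Princeton University Press, 1962.

\bibitem{MW} J.~M. Melenk and T.~Wurzer. On the stability of the boundary trace of the polynomial $L^2$-projection on triangles and tetrahedra. arXiv:1302.7189.

\bibitem{Pi} J.-C. Picard. Maximal closure of a graph and applications to combinatorial problems. \emph{Management Sci.} 22 (1976), 1268--1272.

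\bibitem{Sch} C.~Schwab. \emph{$p$- and $hp$-Finite Element Methods}. Oxford University Press, 1998.

\bibitem{St} R.~Stevenson. The completion of locally refined simplicial partitions created by bisection. \emph{Math. Comp.} 77 (2008), 227--241.

\bibitem{Ve} A.~Veeser. Approximating gradients with continuous piecewise polynomial functions. \emph{Found. Comput. Math.} 16 (2016), 723--750.

\bibitem{Vo} M.~Vohral\'ik. $p$-robust equivalence of global continuous and local discontinuous approximation, a $p$-stable local projector, and optimal elementwise $hp$ approximation estimates in $H^1$. Preprint, 2024.

\bibitem{WH} T.~Warburton and J.~S. Hesthaven. On the constants in $hp$-finite element trace inverse inequalities. \emph{Comput. Methods Appl. Mech. Engrg.} 192 (2003), 2765--2773.

\end{thebibliography}
\end{document}
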